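# POSITIVE CHAOTIC VOLUME IN SEMI-QUANTUM CHAOS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A classical oscillator $A$, coupled to a quantum oscillator $x$ by the term $\frac12e^2A^2x^2$, evolves together with the variance $G=\langle x^2\rangle$ under a classical Hamiltonian. Cooper, Dawson, Meredith and Shepard found numerically that a finite fraction of its orbits have a positive Lyapunov exponent. We prove that such orbits fill a positive volume of the energy shell, so that the Kolmogorov–Sinai entropy is positive. This holds for every nonzero coupling on a set of energies of positive density, and at all large energies in a range of couplings $e\asymp E^{3/2}$. The Hamiltonian is not perturbed and no computer calculation is used.

## 1 Introduction

Chaos is visible in a random choice of initial conditions only if the orbits with positive Lyapunov exponent occupy a positive volume. Cooper, Dawson, Meredith and Shepard [1] estimated this *chaotic volume* numerically for a coupled quantum-classical system. Later evidence for this and related systems is also numerical [2–4]. A horseshoe would not settle the question, since horseshoes have zero volume [5].

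Positive volume has mostly been proved for systems that are designed or perturbed for the purpose [6–8]. The recent exception is the standard map at large parameter, treated by OpenAI [9] and made quantitative by Slijepčević [10]. Those theorems concern one family of maps, and they use strong expansion on nearly all of its phase space. We know of no published proof of positive chaotic volume for the system of [1]. Here we give one.

The Lagrangian is $\frac12\dot x^2+\frac12\dot A^2-\frac12(m^2+e^2A^2)x^2$, with $x$ an operator and $A$ classical. In units with $m=1$, the Gaussian states of [1] evolve under

$$H=\frac{\Pi_A^2}{2}+2\Pi_G^2G+\frac1{8G}+\frac12(1+e^2A^2)G .\tag{1}$$

For $e>0$ and $E>\frac12$ the shell $H=E$ is compact and smooth. Its chaotic volume is the Liouville measure of the points with positive Lyapunov exponent. By Pesin's formula [11], the Kolmogorov–Sinai entropy is the average of the largest exponent, so it is positive exactly when this volume is.

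**Theorem.**

(a) *There is $c_0>0$ such that, for every $e>0$, the energies with positive chaotic volume include an open set of lower density at least $c_0$.*

(b) *There is $C_0$ such that, for every $C_1>C_0$, the chaotic volume is positive whenever $C_0\le eE^{-3/2}\le C_1$ and $E$ is sufficiently large.*

The proof has three parts.

1. At high energy the surface of section near $A=\Pi_A=0$ tends to the kicked Kerr map of Milburn and Holmes [12].
2. Returns of that map to small periodic discs imitate any Hamiltonian map of a disc. We use rescaling near tangencies and secondary tangencies [13], the anti-integrable limit [14], and approximation by shears [15]. The imitation in [13] requires arbitrary perturbations. We instead gain the missing parameters one at a time.
3. We construct a disc map whose chaotic volume survives all small perturbations. The growth deficit and the two estimates in Lemmas 2 and 3 follow [9,10]. We prove them for our map, and combine them by a direct induction in place of the balance across scales used there.

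## 2 Solutions of the classical equations

Limits of maps are in $C^\infty$ on compact sets. Auxiliary notation is local to each subsection.

### 2.1 The surface of section

Put

$$\Omega=e\sqrt{2E},\qquad \ell=\frac1{4E},\qquad \nu=\Omega\ell^2=\frac{\sqrt2}{16}\,eE^{-3/2},$$

and let $G=2E\rho^2$, $eA=\Omega^{-1/2}y$, $p=\dot y/\Omega$. Then

$$\frac H{2E}=\mathcal E+\frac k\Omega,\qquad \mathcal E=\frac12\Big(\dot\rho^2+\rho^2+\frac{\ell^2}{\rho^2}\Big),\qquad k=\frac12(p^2+\rho^2y^2),$$

with symplectic form $d\rho\wedge d\dot\rho+\Omega^{-2}dy\wedge dp$. The angle $\tau$ (mod $\pi$) conjugate to $\mathcal E$ is given by

$$\rho^2=\frac{\ell^2}{\mathcal E+S}+2S\cos^2\tau,\qquad S=\sqrt{\mathcal E^2-\ell^2}.\tag{2}$$

Let $\rho_0(\tau)$ be the value at $\mathcal E=\frac12$, and put $\Phi=\Omega\int_0^\pi\rho_0\,d\tau$. We take the section $\tau=0$ with coordinates $(y,p)$.

Let $(\varphi,I)$ be polar coordinates in the plane, with $I$ proportional to the squared radius. Define $\mathcal M_{r,\theta}$ as the squeeze $\mathrm{diag}(r^{1/2},r^{-1/2})$ followed by the twist $\varphi\mapsto\varphi+\theta+I$.

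The WKB amplitudes of $y''+(\nu+s^2)y=0$ at $s=\mp\infty$ are related by [16]

$$B_\nu:\ \zeta\mapsto\alpha\zeta+\beta\bar\zeta,\qquad |\beta|^2=|\alpha|^2-1=\exp(-\pi\nu),$$

where $\alpha$ and $\beta$ are continuous in $\nu\ge0$.

**Proposition 1.** *Let $\Omega\to\infty$, with $\nu$ converging in $[0,\infty)$ and $\Phi$ converging mod $2\pi$. Then the return map converges. Its limit is conjugate, by a diffeomorphism of constant Jacobian, to $\mathcal M_{r,\theta}$ with the limiting values of $r=(|\alpha|+|\beta|)^2$ and $\theta=\arg\alpha-\Phi$.*

*Proof.* By (2), $w=\rho^2/\rho_0^2$ is analytic and bounded in a fixed complex disc about $\mathcal E=\frac12$, uniformly in $\tau$ and small $\ell$. Also $\partial_{\mathcal E}w\to2$ at the centre for $\tau\ne\pi/2$.

On the shell $\mathcal E=\frac12-k/\Omega$. With $\tau$ as time, $(y,p)$ moves under the Hamiltonian $\Omega k$. Solving for $k$, with $p$ and $\rho_0y$ in bounded complex sets, gives

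$$\Omega k=\Omega k_0-\tfrac12k_0\rho_0^2y^2\,\partial_{\mathcal E}w+O(\Omega^{-1}),\qquad k_0=\tfrac12(p^2+\rho_0^2y^2).\tag{3}$$

On the same sets $d\tau/dt=1+O(\Omega^{-1})$.

Under the linear flow of $\Omega k_0$, the variable $\zeta=(\rho_0^{1/2}y+i\rho_0^{-1/2}p)/\sqrt2$ obeys

$$\frac{d\zeta}{d\tau}=-i\Omega\rho_0\zeta+\frac{\rho_0'}{2\rho_0}\bar\zeta .$$

We have $|\tau-\pi/2|\le C\rho_0$, $|\rho_0'|\le C$ and $|\rho_0''|\le C/\rho_0$. Integration by parts therefore shows that $\zeta\exp(i\Omega\int\rho_0)$ is constant, up to a relative error $O(T^{-2})$, on each side of the interval $|\tau-\pi/2|\le T\Omega^{-1/2}$.

Inside that interval put $s=\sqrt\Omega\,(\tau-\pi/2)$. The equation then converges to $y''+(\nu+s^2)y=0$. Letting $T\to\infty$ after $\Omega\to\infty$, we find that the linear flow is a rapid rotation interrupted by $B_\nu$. The quantities $p$ and $\rho_0y$ stay bounded throughout.

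Use this linear flow as a moving frame. The rest of (3) is analytic and uniformly bounded on bounded complex sets, with $\bar\zeta$ treated as an independent variable. For $\tau\neq\pi/2$ it equals

$$-\rho_0^2|\zeta|^2\big(|\zeta|^2+\mathrm{Re}\,\zeta^2\big)+o(1).$$

The integral of the oscillating term over any interval tends to zero. By Gronwall's inequality the solutions converge, uniformly on bounded complex sets, to those of the Hamiltonian $-\cos^2\tau\,|\zeta|^4$. Cauchy's estimates give convergence of the derivatives.

The limit is $VB_\nu V$, where $V\zeta=\zeta\exp[i(\pi|\zeta|^2-\Phi)/2]$. It is conjugate to $V^2B_\nu$, and the polar decomposition of $B_\nu$ gives the stated form. ∎

### 2.2 Reduction of the theorem

Call an area-preserving map of the plane or cylinder *tame* if it is a limit of area-preserving embeddings with the following two properties. Their domains exhaust the surface. Each has zero Lyapunov exponent almost everywhere on each of its compact invariant sets.

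Limits of tame maps are tame. The same holds for limits of $\Psi_n^{-1}g_n^{k_n}\Psi_n$, where the $g_n$ are tame and the $\Psi_n$ are charts of constant Jacobian with exhausting domains. Both facts follow by a diagonal argument, since a fixed iterate depends continuously on the map.

**Proposition 2.** *Suppose that one of the following holds:*

(i) *for some $r>1$, all the maps $\mathcal M_{r,\theta}$ are tame;*

(ii) *there are tame maps $\mathcal M_{r_n,\theta_n}$ with $r_n\downarrow1$.*

*Then every Hamiltonian diffeomorphism supported in a disc agrees on that disc with a tame map.*

**Proposition 3.** *There is a Hamiltonian diffeomorphism $f_0$, supported in a disc, with the following property. Every area-preserving embedding close enough to $f_0$ on that disc has a compact invariant region on which the Lyapunov exponent has positive integral.*

*Proof of the Theorem.* The two propositions show that neither (i) nor (ii) holds. If the chaotic volume vanishes along a sequence as in Proposition 1, the limit map is tame, because the return times are bounded.

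For (a), fix $e$ and let $E\to\infty$. Then $\nu\to0$ and $r\to(1+\sqrt2)^2$. For this $r$, the angles $\theta$ with $\mathcal M_{r,\theta}$ not tame form a nonempty open set. Choose a closed arc in it. Every large $E$ with $\arg\alpha(0)-\Phi(E)$ in the arc has positive chaotic volume, since otherwise a subsequence would have a tame limit.

From $|\ell\,\partial_\ell\rho_0|\le C\ell$ we get $\Phi=(2+o(1))\Omega$ and $d\Phi/dE=(1+o(1))\Omega/E$. The energies that fall in the interior of the arc therefore have density equal to its length divided by $2\pi$.

For (b), no $\mathcal M_{r,\theta}$ is tame when $r-1$ is small, that is, when $\nu\ge\nu_0$ for some $\nu_0$. Apply the same subsequence argument to any compact interval of such $\nu$. ∎

### 2.3 Periodic discs: proof of Proposition 2

Let $\mathcal P_N$ be the family of *chains*

$$p_j(x_j)-\kappa_{j-1}x_{j-1}-\kappa_jx_{j+1}=0,\qquad j\in\mathbb Z,$$

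of period $2N$, with

$$\deg p_j\le2,\qquad p_{1-j}=p_j,\qquad \kappa_{-j}=\kappa_j\ne0,\qquad \kappa_0\kappa_N>0 .$$

A chain is called tame if its period map is tame. We shall show that all chains are tame. By translation, scaling and passage to limits, it suffices to treat $p_j=x^2+a_j$, with the *links* $\kappa_j$ given up to a common real factor.

A chain is the Euler–Lagrange equation of a nearest-neighbour action. For any such action, the links are minus the mixed second derivatives. Mark some of the sites, and solve the equations on the *passages* between consecutive marked sites. This leaves equations $\mathcal R_i(x_{i-1},x_i,x_{i+1})=0$ for the marked sites alone. Cramer's rule gives

$$-\frac{\partial\mathcal R_i}{\partial x_{i+1}}=-\frac{\partial\mathcal R_{i+1}}{\partial x_i}=\frac{\prod\kappa_j}{\det\mathcal H}.\tag{4}$$

Here the product runs over the links of the passage, and $\mathcal H$ is the Hessian at its interior sites. We call (4) the *coupling* of the passage.

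**Lemma 1.** *Take a sequence of such recurrences, each describing a tame map. Let the marked sites have period $2N$ and be symmetric under $i\to1-i$. Suppose that on a fixed complex polydisc:*

- *$\mathcal R_i$ converges to a function of $x_i$ alone, with a double zero at the centre and second derivative $2b_i\neq0$ there;*
- *the couplings divided by $\varpi$ converge to functions with central values $k_i\ne0$, where $\varpi\to0$.*

*Let $x^*$ be the periodic solution of $\partial\mathcal R_i/\partial x_i=0$ near the centre, and put $\mu_i=\mathcal R_i(x^*)$. If $\mu_i=\varpi^2a_i$ for $1\le i\le N$, then the chain with $p_i=a_i+b_ix^2$ and links $k_i$ is tame.*

*Proof.* The point $x^*$ exists by the implicit function theorem, and it is symmetric by uniqueness. Put $x=x^*+\varpi\tilde x$. By Taylor's formula,

$$\varpi^{-2}\mathcal R_i\to a_i+b_i\tilde x_i^2-k_{i-1}\tilde x_{i-1}-k_i\tilde x_{i+1}.$$

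Since the couplings do not vanish, $(\tilde x_0,\tilde x_1)$ is a chart of phase space. The area density in this chart is proportional to the coupling, so after normalization it tends to 1. Replacing $\tilde x_0$ by the integral of this density in $\tilde x_0$ makes the Jacobian constant. The rescaled return map converges to the period map of the chain. ∎

**Step 1: $\mathcal P_1$ is tame.** The squeeze acts by $(\varphi,I)\mapsto(\psi(\varphi),I/\psi'(\varphi))$, where $1/\psi'=r\cos^2\varphi+r^{-1}\sin^2\varphi$.

In case (ii), fix $K>0$ and choose $I_n$ with $\theta_n+I_n\in2\pi\mathbb Z$ and $(r_n-1)I_n\to K$. In the coordinates $(\varphi,I-I_n)$ the maps converge to the standard map $I'=I+K\cos2\varphi$, $\varphi'=\varphi+I'$. So this map is tame for every $K$.

Both families have the action

$$\sum_j\Big(\tfrac12I_{j+1}^2+\tfrac K2\sin2\varphi_j\Big),\qquad I_{j+1}=\varphi_{j+1}-\psi(\varphi_j)+2\pi n_{j+1}-\theta,$$

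with integers $n_j$. In case (i) we have $K=0$. In case (ii) we have $\psi=\mathrm{id}$ and $\theta=0$. The action is invariant under reversal of time combined with $\varphi\mapsto\pi/2-\psi(\varphi)$.

Multiply the action by $\lambda\to0$ and take $2\pi n_j=J_j/\lambda+O(1)$. In case (ii) also put $K=1/\lambda+\sigma$. The links are now of order $\lambda$, and the site equations tend respectively to

$$J_{j+1}/J_j=1/\psi'(\varphi_j),\qquad\text{or}\qquad J_{j+1}-J_j=\cos2\varphi_j .$$

The step from $J=1$ to $J=r$ has a double root at $\varphi=0$, where we set $r=2$ in case (ii). Steps just short of the extreme size have simple roots, and their Hessians tend to zero as the step approaches that size.

Use the periodic sequence of levels $J',1,r,J'',r,1$, with $J'\to1$ and $r\to J''$ two such shorter steps. Mark the double root and its mirror image, using the reflected coordinate at the latter.

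By (4), each of the two passages has coupling of order $\lambda^3$. To leading order it is the central link times a square, and the two central links have the same sign. The coefficients of $\lambda^3$ take all large absolute values as $J'$ and $J''$ vary. Their ratio can therefore be any positive number.

Finally,

$$\mu_1/\lambda=-(1-1/r)\theta+O(1),\qquad\text{or}\qquad \mu_1/\lambda=\sigma+O(1).$$

The bound on the error is independent of the bounded range chosen for $\theta$ or $\sigma$, once $\lambda$ is small. The intermediate value theorem solves $\mu_1=\lambda^6a_1$ for any $a_1$, and Lemma 1 applies.

**Step 2: from $\mathcal P_N$ to $\mathcal P_{N+1}$, for $N\ge2$.** Take $p_j=s^{-j}(x^2-c_j)$ for $1\le j\le N$ and $\kappa_j=s^{-j}$ for $1\le j<N$, where $s>0$. Let $\kappa_0$ and $\kappa_N$ be small. The chain then consists of weakly linked blocks of $N$ sites, alternately reflected.

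An isolated block satisfies $Q(x_1)=0$, where $Q=x_{N+1}$ is computed from

$$x_0=0,\qquad x_{j+1}=x_j^2-c_j-sx_{j-1}.$$

For $s=0$ and $c=(2,\dots,2,4)$ we have $Q(2\cos u)=-4\sin^2(2^{N-1}u)$. The roots $\pm2$ are simple and the others are double.

For $1\le i<N$ choose a double root $F_i$ with $x_i=0$. Its other entries are nonzero. Since $\partial Q/\partial c_j=-\prod_{l>j}2x_l$, the critical values $\gamma_i$ at these roots have an invertible triangular Jacobian in $c_1,\dots,c_{N-1}$. Hence all the $F_i$ persist for small $s$ along a curve $c(s)$.

Call the simple roots near $2$ and $-2$ the *letters* $a$ and $b$. Let $L_a,L_b$ be their first entries and $R_a,R_b$ their last. For $s>0$ either end determines a solution, so $L_a\ne L_b$ and $R_a\ne R_b$.

Let $\tau_a,\tau_b$ be the product of the inner links divided by the determinant of the block Hessian. They are inversely proportional to $Q'$, and

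$$t:=\tau_a/\tau_b=-1+s/2+O(s^2).\tag{5}$$

To see this, note that to first order the only perturbation of $Q$ odd in $x_1$ comes from replacing $P(x_1)=(x_1^2-2)^2-c_2$ by $P(x_1)-sx_1$. This changes $\log|Q'|$ at $x_1=\pm2$ by $s(x_1P''/P'-1)/P'=\pm s/4$.

Now fix $s$. In a block of type $F_i$ mark the first site. The block Hessian is singular and tridiagonal, so the Hessian of the remaining sites is invertible, and they can be eliminated. The resulting equation is $Q$ times a nonvanishing function. Moreover $\omega_i=dx_N/dx_1\ne0$.

Let $k$ be large and even. Form a half period from marked blocks of types

$$F_1,\dots,F_{N-1},F_1,F_1,$$

separated by words of $n=8k$ letters. Join it to its mirror image by two palindromes, also of length $n$. As $n$ is even, each word joins two first sites or two last sites.

Suppose the weak links have size $\lambda$, with $n\lambda\to0$. A contraction in the supremum norm solves each passage, analytically in its end values, with every letter within $O(\lambda)$ of its isolated value. The determinant in (4) factors over the blocks up to $(1+O(\lambda))^n$. This gives two rules.

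- *Product rule.* Up to a factor $1+o(1)$, a coupling is the product of the weak links, the $\tau$'s of the letters, and a factor $\omega_i$ for each marked block attached by its last site.
- *Switching rule.* Suppose that, on one side, the words attached to two marked blocks of the same type first differ at the $j$-th letter. By the mean value theorem, their contributions to $\mathcal R$ differ by minus the coupling across the first $j-1$ letters, times the difference of the facing entries of the $j$-th letters, times $1+o(1)$.

The switching rule also applies to the $\mu_i$. Indeed, the difference of the extrema of two functions lies between the values of their difference at the two extremal points.

Reading outwards, let the words at the first copy of $F_1$ begin with $a^{k+1}$ at the first site and with $d\,b^k$ at the last site, where $d\in\{a,b\}$. Write $\bar d$ for the other letter. At the second copy, change the first letter on both sides. At the third copy, change instead the $k$-th letter on the first side and the $(k+1)$-th on the last. With $q=\kappa_N/\kappa_0$,

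$$\mu_N-\mu_1=-\kappa_0\big[L_b-L_a+q\,\omega_1(R_{\bar d}-R_d)+o(1)\big],$$

$$\mu_{N+1}-\mu_1=-(\kappa_0\kappa_N)^{k/2}\tau_a^{k-1}(R_b-R_a)\big[1-\omega_1\tau_d\,\kappa_N\,t^{1-k}+o(1)\big].$$

Choose $d$ so that the leading part of the first bracket vanishes at some $q_0>0$. That of the second vanishes at $\kappa_N=\lambda_k:=t^{k-1}/(\omega_1\tau_d)$, which is exponentially small by (5). For $i<N$, the quantity $\mu_i$ is a nonzero multiple of $\gamma_i$ up to $O(\lambda_k)$.

Put $\varpi=\kappa_0(\kappa_0\kappa_N\tau_a\tau_b)^{n/2}$, and consider the parameter box

$$|\gamma_i|\le k^{-2},\qquad q/q_0\in[\tfrac12,2],\qquad \kappa_N/\lambda_k\in[\tfrac12,2].$$

The $k$-th powers of the $\tau$'s vary on this box only by factors $1+O(1/k)$. The targets $\varpi^2a_i$ are negligible in all the equations above. Each of these $N+1$ equations changes sign between its own pair of faces. The Poincaré–Miranda theorem therefore gives parameters with $\mu_i=\varpi^2a_i$ for all $i$, and $q\to q_0$ as $k\to\infty$.

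The middle letters are still free. Choose them so that the $i$-th word contains $n/2+m_i$ letters $a$. Here the $m_i$ are any fixed integers, even for the palindromes. The couplings divided by $\varpi$ then tend to $t^{m_i}$, or to $t^{m_i}q_0$ times two factors $\omega$. They are positive for the palindromes.

Lemma 1 thus gives any prescribed chain of $\mathcal P_{N+1}$, with its links correct within factors $t^{\pm2}$. Letting $s\to0$ in (5) completes the step.

**Step 3: from $\mathcal P_1$ to $\mathcal P_2$.** Take

$$p_1=x^2-\tfrac34-\delta\varepsilon^2,\qquad \kappa_1=1,\qquad \kappa_0=2\varepsilon^3,$$

with $\delta$ near 3. The blocks are pairs $(x,y)$ joined by $\kappa_1$. One solution, $B$, lies near $(\frac32,\frac32)$ and has determinant $8+o(1)$.

Near $(-\frac12,-\frac12)$ put $x=-\frac12+\varepsilon X$ and eliminate $y$. The remaining equation is

$$2\varepsilon^3\big[X^3-\delta X+x_+-y_-+O(\varepsilon)\big]=0,$$

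where $y_-$ and $x_+$ are the sites adjacent to the block. The block determinant is $-2\varepsilon^2(3X^2-\delta+O(\varepsilon))$.

At $\delta=3$, a block whose two neighbours are also of this kind has the simple roots $X=0,\pm\sqrt3$. These are our letters. Immediately before $B$ the cubic is $(X-1)^2(X+2)$, and immediately after $B$ it is $(X+1)^2(X-2)$.

In place of a marked block we use the group $(X=-2),\,B,\,(X=-1)$, and we mark $X$ in its last block. The action is divided by $2\varepsilon^4$.

The inverse block Hessians are $O(\varepsilon^{-2})$ and the weak links are $O(\varepsilon^3)$. The two rules of Step 2 therefore hold for words of length $o(1/\varepsilon)$. At $\delta=3$, the factors contributed to a coupling are:

- $\varepsilon/3$ for a letter $0$;
- $-\varepsilon/6$ for a letter $\pm\sqrt3$;
- $-\varepsilon^4/36$ for the pair $(X=-2),B$.

Use two groups per half period, again closed by two palindromes. Give the first group $k$ letters $\sqrt3$ on its left and $k+5$ letters $0$ on its right. For the second group, change the outermost of these letters to $0$ and $\pm\sqrt3$ respectively. With the proper sign, $\mu_2-\mu_1$ is a nonzero multiple of

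$$\frac{\varepsilon^4}{36}\Big(\frac\varepsilon6\Big)^{k-1}(1+o(1))-\Big(\frac\varepsilon3\Big)^{k+4}(1+o(1)).$$

Also $\mu_1=(\delta-3)(1+o(1))+O(\varepsilon)$. The Poincaré–Miranda theorem, on the box $|\delta-3|\le k^{-2}$, $13\le2^{k+1}\varepsilon\le54$, solves both equations $\mu_i=\varpi^2a_i$. Here $\varpi$ is the central value of one of the couplings. At the solution $2^{k+1}\varepsilon\to27$.

Choose the three words of length $Ck+O(1)$, with $C$ large. Let them contain equal numbers of each kind of letter, counting a pair $(X=-2),B$ as four letters $0$. The ratios of their couplings then converge, and the two palindromes have couplings of the same sign.

Changing a letter $\sqrt3$ to $0$ multiplies a coupling by $-2$. Inserting a $0$ and making $k+1$ such changes multiplies it by $\pm9+o(1)$. We may also use the inverse operations, and in the palindromes we use them in symmetric pairs. Since $\log2/\log3$ is irrational, we reach a dense set of the admissible ratios. Lemma 1 now shows that $\mathcal P_2$ is tame.

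**Step 4: arbitrary maps.** By Steps 1–3 every $\mathcal P_N$ is tame. Let $\Sigma(x,y)=(y,x)$, and let $\Gamma$ be the set of compositions of maps $(x,y)\mapsto(p(x)-y,x)$ with $\deg p\le2$. The chains with unit links have the period maps $\Sigma W^{-1}\Sigma W$, with $W\in\Gamma$.

The set $\Gamma$ is a group. It contains the affine area-preserving maps and the flow of $x^3$.

Its closure contains every compactly supported Hamiltonian diffeomorphism, by the argument of [15]. Indeed, $x^2y$ is a sum of cubes of linear forms, and $\{x^k,x^2y\}=kx^{k+1}$. The Lie–Trotter formulas for sums and commutators therefore give the flow of every $x^k$. Powers of linear forms span all polynomials, and any time-dependent Hamiltonian can be approximated by polynomials on a large disc.

Finally, let $W$ be supported in a disc. After a translation we may assume that the disc misses the diagonal. Then $\Sigma W^{-1}\Sigma W$ is tame and equals $W$ on that disc. ∎

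### 2.4 Persistent chaotic volume: proof of Proposition 3

**The map.** Regard $(\mathbb R/\mathbb Z)\times[0,1]$ as an annulus in the plane. For small $\epsilon$ put $S_j=[j\epsilon,1-j\epsilon]^2$.

Take a Hamiltonian with the symmetry of the square, constant outside $S_{1/2}$, whose nested level curves have a common period near $S_1$. Its quarter-period map $U$, suitably oriented, equals $(x,y)\mapsto(1-y,x)$ on $S_1$. Let

$$T(x,y)=(x+\phi(y),y),\qquad \phi'(y)=v(y)=\frac K{1+y^4},$$

cut off outside the annulus, and set $f_0=TU$. On $S_1$,

$$Df_0=\begin{pmatrix}v(x)&-1\\1&0\end{pmatrix}.\tag{6}$$

Let $\Theta$ be $U$ followed by $x\mapsto1-x$. This involution is independent of $K$, equals $\Sigma$ on $S_1$, and satisfies $\Theta f_0^{-1}\Theta=f_0$ on the annulus.

We first choose $\epsilon$ small, then $K$ large, and then $f$ close to $f_0$. Constants $C$ are absolute, and $o(1)$ refers to $K\to\infty$.

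Put $\tilde f=\Theta f^{-1}\Theta$. There is $M=C_\epsilon K$ bounding the derivatives of $f$ and $\tilde f$ of orders one to five. We require $Df$ and $D\tilde f$ to lie within $M^{-10}$ of $Df_0$.

Near both boundary circles $f_0$ is an integrable twist. By Moser's twist theorem [17], $f$ has invariant curves within $\epsilon/2$ of each circle. Let $\mathbb P$ be normalized area on the invariant region between them, and let $\mathbb E$ denote the mean.

**The deficit.** Along an orbit $z_j$, let $P_{ij}=Df^{j-i}(z_i)$ and $g(i,j)=\log_M\|P_{ij}\|$. Call the time $j$ *good* if $z_j\in S_2$, and *bad* otherwise. Choose an $M$-Lipschitz function $0\le b\le1$ that equals 1 outside $S_2$ and has $\mathbb Eb\le C\epsilon$. Define

$$\Delta[i,j]=j-i-g(i,j)+\sum_{i\le l<j}b(z_l),\qquad h[i,j]=\frac{\Delta[i,j]}{j-i},\qquad m_n=\mathbb E\,h[0,n].$$

The *deficit* $\Delta$ is nonnegative and superadditive, and it grows by at most 3 when an interval is extended by one step. Also $0\le h\le2$ and $m_n\le m_{2n}$.

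It suffices to prove $m_n\le\frac12$ for all dyadic $n$. The mean Lyapunov exponent is then at least $\frac12\log M$.

Put $c=0.99$. We use Pliss's lemma [18] in the following form. Suppose a sequence has increments at most 1, and they fall short of 1 by $\Gamma$ in total. Then at all but $100\Gamma$ indices, the increments average at least $c$ on every interval ending there. The same holds for intervals starting there.

**Lemma 2.** *There are absolute constants $\delta_0>0$ and $n_0$ such that, for large $K$ and all $n\ge n_0$,*

$$\mathbb P\big(\Delta[-n,0]\le\delta_0n,\ \ \Delta[0,n]\le\delta_0n,\ \ g(-n,n)\le\delta_0n\big)\le M^{-n/200}.$$

*Proof.* On this event, the unit vector $u$ most contracted by $P_{0,-n}$ has length at most $M^{-(1-2\delta_0)n}$ at both ends. At most $2\delta_0n$ times are bad. Move the origin to a nearby good time and shorten $n$ accordingly. This costs a factor $n$ in the probability and a constant factor in $\delta_0$.

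Choose a coordinate vector $t_0$ with $|t_0\wedge u|\ge|u|/2$, and rescale $u$ so that $t_0\wedge u=1$. By Fubini's theorem it is enough to work on a segment $z+\theta t_0$ in $S_2$.

We follow two paths. The forward path uses $f$. The backward path uses $\tilde f$, in the coordinates given by $\Theta$. On either path write $z_j,t_j,u_j$ for the images, and $x_j$ for the first coordinate of $z_j$. Then $t_j=\partial_\theta z_j$ and $t_j\wedge u_j=\pm1$, with the plus sign on the forward path. In particular $|t_n|\ge M^{(1-C\delta_0)n}$.

Call $j$ *regular* if:

- the times $j-1,j,j+1$ are good;
- $|t_i|\le M^{-c(j-i)}|t_j|$ for all $i<j$;
- $|u_{i+1}|\le M^{-c}|u_i|$ for $i=j,j+1$.

By Pliss's lemma, all but $n/100$ indices on each path are regular when $\delta_0$ is small and $n_0$ is large.

*A relation between the paths.* At a regular index, (6) shows that $t_j$ makes an angle $\vartheta_j=O(M^{-c})$ with the horizontal. It also shows that $u_j$ is parallel to $(1/v(x_j)+O(M^{-2.9}),\,1)$.

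Write $u_i=R_it_i\pm t_i^\perp/|t_i|^2$. Then $R_{i+1}-R_i=\pm\rho_i$, where

$$\rho_i=\frac{\langle A_it_i^\perp,t_{i+1}\rangle}{|t_i|^2|t_{i+1}|^2}$$

and $A_i$ is the derivative at step $i$. Consequently

$$\pm R_0=F(\theta)+O\big(M^{-2.9}|t_j|^{-2}\big),\qquad F=\frac{\tan\big(\vartheta_j+\arctan(1/v(x_j))\big)}{|t_j|^2}-\sum_{i<j}\rho_i .\tag{7}$$

The function $F$ does not involve $u$, and $R_0$ is the same for the two paths.

*Derivatives.* Let $j$ be regular at $\theta_*$. Put $L=|t_j(\theta_*)|$ and $\partial=L^{-1}\partial_\theta$, and consider the window $|\theta-\theta_*|\le M^{-0.01}/L$.

As long as $|\partial z_i|\le2M^{-c(j-i)}$ for all $i\le j$, the chain rule and induction on $k$ give, for $2\le k\le5$,

$$|\partial^kz_i|\le C\sum_{l<i}M^{i-l}M^{-kc(j-l)}\le CM^{1-kc}M^{-kc(j-i)}.$$

At $\theta_*$ we have $|\partial z_i|\ge M^{-(j-i)}$. The case $k=2$ therefore shows that each $t_i$ changes by a relative amount $o(1)$, so the assumption holds throughout the window. It follows that, for $1\le k\le4$,

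$$|\partial^kt_i|\le CM^{-0.98k(j-i+1)}|t_i|,\qquad \|\partial^kA_i\|\le CM^{1-kc(j-i)}.$$

Hence $|\partial^4\rho_i|\le CL^{-2}M^{-1.92(j-i)}$. In the first term of $F$, each derivative falling on $t_j$ gains a factor $M^{-0.98}$, while $(1/v)''''=24/K$. Thus

$$\partial_\theta^4F=(24+o(1))\,L^2/K .\tag{8}$$

The sign is the same on both paths.

Now take regular indices on the two paths whose *levels* $\log_M|t_j|$ differ by at most $\frac12$, and let $L$ be the larger of the two lengths. By (8), the sum $F_++F_-$ has fourth derivative at least $L^2/M$ in the window. By (7), its modulus is at most $CM^{-1.9}L^{-2}$ at every point of the event where the same two indices are regular. Such points therefore lie in at most five intervals, each of length at most $CM^{-0.22}/L$.

*Covering.* Levels change by at most 1 per step, and the levels of regular indices are at least $c$ apart. So every regular forward index $j\le n/2$ has a backward partner with level within $\frac12$. An irregular backward index is the partner of at most two of them. Keeping every third regular pair leaves at least $n/10$ pairs, whose larger levels are more than 2 apart.

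Record the indices of these pairs, and their larger levels rounded down to a multiple $\lambda$ of $0.01$. All three lists are increasing, so there are at most $C^n$ records.

Fix a record. For each of its levels $\lambda$, an interval of length $M^{-\lambda-0.02}$ meets the corresponding set of $\theta$ in a set covered by five intervals of length $M^{-\lambda-0.12}$. Subdividing a cover down to the next level at most doubles its total length. The set therefore has measure at most $2(10M^{-0.1})^{n/10}$. Summing over the records proves the lemma. ∎

**Lemma 3.** *Let $\beta=10^{-4}$. Let $I$ be a time interval of length $L\ge10^4$, and let $W_\pm$ be subintervals at its two ends, of length at most $L/32$. For Lipschitz functions $F_\pm$ with values in $[0,1]$,*

$$\mathbb E\big[\mathbf 1_{h(I)\le\beta}\,F_-(h(W_-))\,F_+(h(W_+))\big]\le C\prod_\pm\Big(\mathbb E F_\pm(h(W_\pm))+\mathrm{Lip}(F_\pm)M^{-L/4}\Big).$$

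*Proof.* Suppose $h(I)\le\beta$. At the right end of $I$, choose a coordinate vector whose pull-back across $I$ has length at least half the norm of the derivative. Call its pull-backs $s_j$. Do the same at the left end for $\tilde f$.

By Pliss's lemma, at least $L/6$ times $t$ in the middle third of $I$ are good and satisfy $|s_{t+j}|\le M^{-cj}|s_t|$ up to the right end, together with the analogous backward condition. Averaging over $t$, it is enough to prove the estimate with $\mathbf 1_{h(I)\le\beta}$ replaced by these conditions at one time, say $t=0$, for one of the four choices of vectors.

Let $\Psi$ be the coordinate at the right end that is constant along the chosen vector, viewed as a function of $z_0$. By area preservation, $s_0$ is tangent to the level curves of $\Psi$, and $|s_0|=|\nabla\Psi|$. Put $\sigma=|s_0|$ at the given point, and use primes for other points of its level curve.

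Follow that curve in $S_1$ as long as $|s_j'|\le2\sigma M^{-cj}$ for all $j$ and $|s_0'|\ge\sigma/2$. By (6) it is a graph over $y$ with slope $O(M^{-c})$, and $|z_j'-z_j|\le CM^{-cj}$. Hence

$$\|Df(z_i')-Df(z_i)\|\le CM^{1-c\max(i,1)},$$

where (6) is used for $i=0$. Telescoping the products gives

$$|s_j'-s_j|\le C\sigma\sum_{i\ge j}M^{i-j}M^{1-c\max(i,1)}M^{-c(i+1)}\le C\sigma M^{-0.9}M^{-cj}.$$

So the assumed bounds never fail. The curve crosses $S_1$ vertically, and $|\nabla\Psi|$ is constant along it within a factor 2.

At the times in $W_+$, its images have diameter at most $CM^{-0.29L}$. Therefore $h(W_+)$ varies along it by at most $M^{-L/4}$. In the same way $\tilde f$ gives a nearly horizontal curve, along which $h(W_-)$ varies by at most $M^{-L/4}$.

Let $V_+$ be a measurable union of the vertical curves, and $V_-$ one of the horizontal curves. Let $E_+$ and $E_-$ be their traces on the lines $y=\frac12$ and $x=\frac12$. The gradient bounds give $|E_\pm|\le C\,\mathbb P(V_\pm)$.

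The map sending a point of $V_+\cap V_-$ to its two traces is injective. It is locally the restriction of a smooth map with Jacobian at least $1/C$. Thus

$$\mathbb P(V_+\cap V_-)\le C\,\mathbb P(V_+)\,\mathbb P(V_-).$$

Apply this to the curves through points with $F_\pm\ge a_\pm$, and integrate over $a_\pm\in[0,1]$. ∎

Fix a power of two $\delta\le\min(\delta_0/40,\beta/512)$. Enlarge $n_0$ to a sufficiently large absolute power of two. Below, the scales $n,D,N$ are dyadic unless they denote the half-length of an excursion.

Call a time $t$ *$D$-trapped* if both $\Delta[t-D,t]$ and $\Delta[t,t+D]$ are at least $\delta D$. Let $Z_D$ be the event that time 0 is $D$-trapped.

**The deficit comes from trapped times.** We claim that

$$m_N\le C\epsilon+o(1)+C\sum_{n_0<D\le N}\mathbb P(Z_D\setminus Z_{D/2}).\tag{9}$$

Put $x_t=g(0,t)$. If $t-1$ and $t$ are good, (6) gives

$$P_{0,t+1}+P_{0,t-1}=\big(\mathrm{diag}(v_t,v_{t-1})+o(1)\big)P_{0t},$$

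where $v_t$ is the value of $v$ at time $t$. So at such a time $x_t\ge x_{t-1}$ implies $x_{t+1}\ge x_t+1-o(1)$.

Call $t$ a *floor time* if $x_t\le x_{t'}$ for all $t'\in[t,N]$. An *excursion* is an interval $[s,s']$ of length $L\ge2$ between consecutive floor times. On an excursion $x\ge x_s$ and $x_{s'}\le x_s+1$. It contains a local maximum of $x$, and hence a bad time. Therefore

$$N-x_N\le o(1)N+3\,\#\{\text{bad times}\}+\sum_{\text{excursions}}L .$$

Excursions of length at most $3n_0$ contribute at most $3n_0$ per bad time. In particular $m_{n_0}\le C\epsilon+o(1)$, and so $\mathbb P(Z_{n_0})\le C\epsilon+o(1)$.

Consider a longer excursion. Let $\sigma_t$ be the unit vector most contracted by $P_{0t}$. Then

$$|\sigma_t\wedge\sigma_{t+1}|=|P_{0t}\sigma_t\wedge P_{0t}\sigma_{t+1}|\le M^{1-x_t-x_{t+1}}.$$

Summing gives $|\sigma_s\wedge\sigma_{s'}|\le LM^{1-2x_s}$. The singular value decompositions of $P_{0s}$ and $P_{0s'}$ then give $\|P_{ss'}\|\le4LM^2$. Thus $g(s,s')\le\delta L$.

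Choose $D$ with $L\le D<2L$, so that $n_0<D\le N$. If $t$ lies between $2\delta L$ and $4\delta L$ to the left of the midpoint, then

$$\Delta[t,s']\ge(s'-t)-(t-s)-\delta L>\delta D.$$

Suppose the excursion has fewer than $\delta L$ times that are $D$-trapped. Then some such $t$ is not trapped, so $\Delta[s,t]<2\delta L$. The left half of the excursion then has deficit at most $15\delta L$, and likewise the right half. This is the event of Lemma 2, with $n=\lfloor L/2\rfloor$.

These exceptional excursions have mean total length at most $N\sum_{n\ge n_0}(2n+1)M^{-n/200}=o(1)N$, the sum being over all integers. The other long excursions have total length at most $1/\delta$ times the number of trapped times. This proves (9).

**New trapping needs two distant deficits.** Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to 1 on $[\delta/10,\beta/2]$ and to 0 outside $(\delta/20,\beta)$. Put $y_n=\mathbb E\,\chi(h[0,n])^2$. We claim that

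$$\mathbb P(Z_D\setminus Z_{D/2})\le C\big(y_{D/128}+M^{-D/16}\big)^2.\tag{10}$$

We use the avalanche principle [19, Proposition 2.2]. Suppose $A_1,\dots,A_k\in SL(2,\mathbb R)$ have norms at least $\mu>k$, and $\|A_{j+1}A_j\|>\mu^{-1/2}\|A_{j+1}\|\|A_j\|$ for each $j$. Then

$$\log\|A_k\cdots A_1\|=\sum_{j=1}^{k-1}\log\|A_{j+1}A_j\|-\sum_{j=2}^{k-1}\log\|A_j\|+O(k/\mu).$$

Put $w=D/256$. Consider a bounded number of consecutive intervals of length at least $w$, with each adjacent pair having deficit at most $2\delta D$. The principle shows that their union has deficit at most 1 plus the sum of the deficits of the adjacent pairs.

On $Z_D\setminus Z_{D/2}$ we may assume, by symmetry, that $\Delta[0,D/2]<\delta D/2$. Work on the grid of spacing $\delta D/4$. Let $t_+$ be the first grid point with $\Delta[0,t_+]\ge\delta D$. Let $t_-$ be the last grid point with $\Delta[t_-,D/4]\ge\delta D$. Then

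$$-D\le t_-<0,\qquad D/2<t_+\le D,$$

and both of these deficits are at most $2\delta D$.

Divide $[0,t_+]$ into one initial interval, ending in $(D/2-2w,\,D/2-w]$, and intervals of length $w$. The first adjacent pair has deficit below $\delta D/2$. So another pair $W_+\subset[D/2-2w,t_+]$ has $h(W_+)\ge\delta/10$. Similarly there is $W_-\subset[t_-,2w]$ of length $2w$ with $h(W_-)\ge\delta/10$. Both satisfy $h(W_\pm)\le256\delta\le\beta/2$.

Cutting $[t_-,t_+]$ at $D/8$ and $D/4$ shows that its deficit is at most $5\delta D$. The smallest interval $I$ containing $W_-$ and $W_+$ has length at least $D/4$, so $h(I)\le\beta$. There are only $C$ possible positions for $W_\pm$. Lemma 3 with $F_\pm=\chi^2$ gives (10).

**Summing over scales.** Let $h_1,h_2$ be the values of $h$ on the two halves of $[0,2n]$, and write

$$h=h[0,2n]=\tfrac12(h_1+h_2)+d .$$

Here $0\le d\le2$ and $\mathbb Ed=m_{2n}-m_n$. Elementary algebra gives

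$$(h-h_1)^2+(h-h_2)^2\le h_1^2+h_2^2-2h^2+12d .$$

Let $s_n$ be the mean of the left side. The right side telescopes over dyadic $n$, so

$$\sum_{n<N}s_n\le Cm_N.\tag{11}$$

Now take $I=[0,n]$ and end windows $W_\pm$ of length $n/32$. Put $\tilde\chi(u)=\min(1,40u/\delta)$. If $\chi(h(I))>0$, then $\delta/20<h(I)<\beta$. In that case either $\tilde\chi(h(W_-))=1$ or $|h(I)-h(W_-)|\ge\delta/40$. Hence

$$\chi(h(I))^2\le C\sum_\pm|h(I)-h(W_\pm)|^2+2\cdot\mathbf 1_{h(I)\le\beta}\,\tilde\chi(h(W_-))\,\chi(h(W_+))^2 .$$

For $n\ge n_0$, Lemma 3 gives

$$y_n\le C\sum_{n/32\le l<n}s_l+Cm_{n/32}\,y_{n/32}+CM^{-n/4},$$

with $l$ dyadic. For smaller $n$ we have $y_n\le Cm_n$.

Put $Y_N=\sum_{n\le N}y_n$. By (11), $Y_N\le Cm_N+Cm_NY_N+o(1)$. So there is an absolute $\eta_0>0$ such that $m_N\le\eta_0$ implies $Y_N\le Cm_N+o(1)$.

Inserting this and (10) in (9), we obtain

$$m_{N/2}\le\eta_0\quad\Longrightarrow\quad m_N\le C\epsilon+o(1)+Cm_{N/2}^2 ,$$

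uniformly in $N$. Choose $\eta\le\min(\eta_0,\frac12)$ with $C\eta\le\frac12$. Then choose $\epsilon$ and $K$ so that $C\epsilon+o(1)\le\eta/2$. Starting from $m_{n_0}\le\eta$, induction gives $m_N\le\eta$ for all dyadic $N$. This proves Proposition 3, and with it the Theorem. ∎

## 3 Interpretation

The instability reaches the quantum probabilities themselves. Suppose a solution of the linearized equations has $\delta G=0$ on a time interval. Hamilton's equations then give $\delta\Pi_G=0$ and $A\,\delta A=0$, so the solution vanishes unless $A\equiv0$.

On compact sets away from the plane $A=\Pi_A=0$, the size of $\delta G$ over a unit time therefore controls the whole tangent vector. By Poincaré recurrence, for almost every chaotic orbit and every initial error that grows at the rate $\lambda>0$,

$$\limsup_{t\to\infty}\frac1t\log|\delta\langle x^2(t)\rangle|=\lambda .$$

Thus the position distribution of the quantum oscillator depends exponentially on the initial data, with positive probability on the energy shell.

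The Gaussian form of the state is not essential. For any state with finite second moments, $G=\langle x^2\rangle$ obeys (1) with $1/(8G)$ replaced by $\mathcal U^2/(2G)$, where

$$\mathcal U^2=\langle x^2\rangle\langle\dot x^2\rangle-\tfrac14\langle x\dot x+\dot xx\rangle^2$$

is conserved. This only multiplies $\ell$ by $2\mathcal U$. The Theorem therefore holds for each fixed $\mathcal U$, with $C_0$ rescaled. In particular it holds for every initial number state.

The Theorem proves positivity but gives no useful size. The chaotic regions we construct are small periodic discs near $A=\Pi_A=0$, and the constants are not explicit. We have not proved the large chaotic fractions reported in [1] at $E\le2$. Our result concerns the single-mode semi-quantum equations, and it makes no claim about the many-mode pair production problem or about the system in which $A$ is also quantized [3].

## References

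[1] F. Cooper, J. F. Dawson, D. Meredith and H. Shepard, Phys. Rev. Lett. **72**, 1337 (1994); chao-dyn/9309004.

[2] F. Cooper, J. Dawson, S. Habib, Y. Kluger, D. Meredith and H. Shepard, *Semiquantum chaos and the large N expansion*, chao-dyn/9411004.

[3] F. Cooper, J. Dawson, S. Habib and R. D. Ryne, *Chaos in time dependent variational approximations to quantum dynamics*, quant-ph/9610013.

[4] A. K. Pattanayak and W. C. Schieve, chao-dyn/9404001; T. Blum and H.-Th. Elze, chao-dyn/9511007; A. M. Kowalski and R. Rossignoli, arXiv:1802.10251.

[5] R. Bowen and D. Ruelle, Invent. Math. **29**, 181 (1975).

[6] V. Donnay and C. Liverani, Commun. Math. Phys. **135**, 267 (1991).

[7] P. Berger and D. Turaev, Adv. Math. **349**, 1234 (2019).

[8] *Positive Liouville entropy near the round two-sphere*, arXiv:2612.10547; *Density of positive metric entropy in convex billiards*, arXiv:2612.45986.

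[9] OpenAI, *Positive metric entropy for the standard map at large parameters*, preprint (2026), github.com/openai/math.

[10] S. Slijepčević, *Positivity of metric entropy of the standard map at large parameters*, arXiv:2611.09361.

[11] Ya. B. Pesin, Russ. Math. Surveys **32**(4), 55 (1977).

[12] G. J. Milburn and C. A. Holmes, Phys. Rev. A **44**, 4704 (1991).

[13] S. Gonchenko, D. Turaev and L. Shilnikov, Nonlinearity **20**, 241 (2007).

[14] S. Aubry and G. Abramovici, Physica D **43**, 199 (1990).

[15] D. Turaev, Nonlinearity **16**, 123 (2003); E. Andersén and L. Lempert, Invent. Math. **110**, 371 (1992).

[16] A. I. Nikishov, Sov. Phys. JETP **30**, 660 (1970); *NIST Digital Library of Mathematical Functions*, §12.14.

[17] J. Moser, Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II, 1 (1962).

[18] V. A. Pliss, Differ. Uravn. **8**, 268 (1972); for the form used here see [10].

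[19] M. Goldstein and W. Schlag, Ann. of Math. **154**, 155 (2001).
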